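\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\ft}{\mathfrak t}
\newcommand{\OS}{\mathrm{OS}}
\newcommand{\eps}{\varepsilon}

\title{Subspace complements beyond rational coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study how much of the multiplicative topology of a complex subspace arrangement can be read from its lattice. Let $V$ be a finite dimensional complex vector space and $X$ a finite set of its subspaces that contains $0$ and is closed under sums. We regard $X$ as a lattice ordered by inclusion and labeled by dimension. The arrangement consists of the annihilators $A^\circ\subset V^*$ of the nonzero $A\in X$, and $C(X)$ denotes its complement.

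Goresky and MacPherson \cite{GM} computed the cohomology groups of $C(X)$ from the labeled lattice, and De Concini and Procesi \cite{DCP} showed that this lattice determines the rational homotopy type. Yuzvinsky \cite{Y2} connected the two results by means of the following differential graded algebra (DGA). For a commutative ring $R$, let $CM(R)$ be the free $R$-module on the flags $0=A_0<A_1<\dots<A_k$ of $X$, with degree $2\dim A_k-k$. The differential omits $A_i$ with the sign $(-1)^i$, for $0<i<k$. The product of two flags with tops $A$ and $B$ is zero if $A\cap B\ne0$. Otherwise it is the signed sum, over all shuffles, of the flags of partial sums.

We call a DGA a {\it model} of a space $Y$ over $R$ if quasi-isomorphisms of associative DGAs join it to the singular cochain algebra $S^*(Y;R)$. The space is {\it formal} over $R$ if $H^*(Y;R)$ is a model. Yuzvinsky proved that $CM(\Q)$ is a model of $C(X)$ and deduced a product formula for $H^*(C(X);\Q)$. He conjectured that the formula holds over $\Z$, and he proposed $CM(\Z)$ as a candidate for an integral model.

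The conjecture was proved by Deligne, Goresky and MacPherson \cite{DGM} and by de Longueville and Schultz \cite{LS}. The rational model was extended to other arrangements by Zakharov \cite{Za}. Less is known about cochains with other coefficients. Cirici and Horel \cite{CH1,CH2} obtained formality and models in ranges of degrees that depend on the prime. Salvatore \cite{Sa} proved that the configuration space of $n\ge4$ points in $\CC$ is not formal over $\mathbb F_2$, so $CM(\Z)$ is not always a model. Matei \cite{Ma} reported nonzero Massey products modulo $p$ for the reflection arrangement of $G(p,1,3)$ and asked for a criterion of formality modulo $p$. For hyperplane arrangements, the lattice determines neither the fundamental group \cite{Ry} nor its profinite completion \cite{Su}.

Our first result extends the product formula to every multiplicative cohomology theory. For $A\in X$ put
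$$K_A=|[0,A]|\big/\big(|[0,A)|\cup|(0,A]|\big),\qquad K_0=S^0,$$
where $|P|$ is the order complex of $P$. If $A\cap B=0$, the sum $[0,A]\times[0,B]\to[0,A+B]$ induces a map $s_{A,B}:K_A\wedge K_B\to K_{A+B}$.

\medskip\noindent
{\bf Theorem A} (Theorem \ref{product}). {\it For every ring spectrum $\E$ there are isomorphisms
$$\E^n(C(X))\cong\bigoplus_{A\in X}\tilde\E_{2\dim A-n}(K_A).$$
The product of the summands of $A$ and $B$ is induced by $s_{A,B}$ if $A\cap B=0$ and is zero otherwise.}

\medskip
On cellular chains $s_{A,B}$ is the shuffle product. Thus ordinary cohomology gives back the main theorem of \cite{Y2} and its integral version. The theorem also covers $K$-theory, cobordism and stable cohomotopy.

Next we decide exactly when $CM(R)$ is a model of a hyperplane complement. A flat, viewed as a set of hyperplanes, is {\it connected} if its matroid is connected. Call a hyperplane arrangement {\it tree-like} if its hyperplanes are the vertices of a tree in which every connected flat spans a subtree.

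\medskip\noindent
{\bf Theorem B} (Theorem \ref{criterion}). {\it Let $M$ be the complement of a central complex hyperplane arrangement, and let $R$ be a commutative ring that is not a $\Q$-algebra. The following are equivalent:

(i) $CM(R)$ is a model of $M$;

(ii) $M$ is formal over $R$;

(iii) the arrangement is tree-like;

(iv) $M$ is homotopy equivalent to a union of coordinate subtori of a compact torus.}

\medskip
So formality modulo $p$ is a combinatorial property of hyperplane arrangements, and it does not depend on $p$. This is the criterion Matei asked for, in the case of arrangements. It also extends Salvatore's theorem to all primes.

One could still hope for some other integral model built from the lattice, at least for simply connected complements. There is none.

\medskip\noindent
{\bf Theorem C} (Corollary \ref{nomodel}). {\it For every prime $p$ and every $r$ there are two arrangements with isomorphic labeled lattices whose complements are $r$-connected and have no common model over any field of characteristic $p$. Moreover, one labeled lattice can carry arbitrarily many homotopy types of $r$-connected complements.}

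\medskip
Together with \cite{Y2}, this shows that the labeled lattice determines $S^*(C(X);R)$ for all arrangements if and only if $R$ is a $\Q$-algebra. We do not classify the arrangements of higher codimension for which $CM(R)$ is a model. By Proposition \ref{nocriterion}, over a field of odd characteristic no such classification in terms of the labeled lattice exists.

Section 2 contains the proof of Theorem A. In Section 3 we find the homotopy type of a tree-like complement. In Section 4 we show that formality of any other hyperplane complement yields a logarithm for the multiplicative formal group, which cannot exist in characteristic $p$. In Section 5 we twist a graphic arrangement by a flat line bundle and recover the Chern class of the bundle from a triple product. In Section 6 we transfer this invariant to highly connected complements.

\section{Product formula in generalized cohomology}

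In this section, we realize the Goresky--MacPherson summands by maps of spaces and multiply these maps. The generic points below come from Ziegler and \v Zivaljevi\'c \cite{ZZ}, and their use for products in ordinary cohomology comes from \cite{LS}. Put $C=C(X)$.

Let $P\subseteq[0,A]$ contain $0$ and $A$. A point $t\in|P|$ has barycentric coordinates $t_B$, and $\min t$ denotes the least $B$ with $t_B>0$. Put $\partial P=\{t: t_0t_A=0\}$. Call a continuous map $q:|P|\to A^*$ {\it admissible} if $q(t)$ always vanishes on $\min t$ and $q(t)\ne0$ whenever $t_A=0$. For such $q$ define
$$\theta_q:C\times|P|\to A^*,\qquad\theta_q(v,t)=t_A\,v|_A-q(t).$$
This map has no zeros on $C\times\partial P$. That is clear if $t_A=0$. If $t_A>0$ and $t_0=0$, its restriction to $\min t$ is $t_Av|_{\min t}\ne0$. So $\theta_q$ is a map of pairs into $(A^*,A^*\setminus0)$, and it defines a homotopy class $C_+\wedge(|P|/\partial P)\to S^{2\dim A}$. We always use the complex orientations.

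For each $B\in X$ choose $p_B\in B^\circ$ that is nonzero on every larger element of $X$. If $B_0<\dots<B_m<A$, the restrictions of the $p_{B_i}$ to $A$ are linearly independent. Hence the restriction to $A$ of
\begin{equation}\label{generic}
q_A(t)=\sum_{B<A}t_Bp_B
\end{equation}
is admissible on $[0,A]$. We obtain $\theta_A:C_+\wedge K_A\to S^{2\dim A}$.

\begin{lemma}\label{unique}
Any two admissible maps on $|P|$ are homotopic through admissible maps. In particular, the homotopy class $\theta_A$ does not depend on the points $p_B$.
\end{lemma}

\begin{proof}
We build the homotopy over the simplexes $\sigma=(B_0<\dots<B_m)$ by induction on $m$. If $B_m=A$, we must extend a map from $\partial(\sigma\times[0,1])$ to the vector space $(A/B_0)^*$, which is always possible. If $B_m<A$, the target is $(A/B_0)^*\setminus0$. It is homotopy equivalent to a sphere of dimension at least $2m+1$, while $\partial(\sigma\times[0,1])$ is an $m$-sphere. Again an extension exists.
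\end{proof}

\begin{proposition}\label{split}
For every spectrum $\E$, the maps $\theta_A$ induce isomorphisms $\bigoplus_A\tilde\E_{2\dim A-n}(K_A)\to\E^n(C)$.
\end{proposition}

\begin{proof}
We denote one-point compactification by a hat. For an upper set $F\subseteq X$ put
$$Z_F=\bigcup_{A\in F}A^\circ,\qquad
Y_F=\bigvee_{A\in F}\big(|F\cap[0,A]|\big/|F\cap[0,A)|\big)\wedge\widehat{A^\circ}.$$
The map $(t,w)\mapsto w+t_A^{-1}q_A(t)$ is proper on $\{t_A>0\}\times A^\circ$ and takes values in $(\min t)^\circ$. It therefore defines maps $Y_F\to\widehat{Z_F}$ compatible with inclusions of upper sets.

These maps are homology isomorphisms. This is trivial for empty $F$. If $F$ has a least element $B$, the summand of $B$ maps identically onto $\widehat{B^\circ}$, and the other summands are contractible. Any other $F$ is a union of two smaller upper sets. Both $Y_F$ and $Z_F$ preserve unions and intersections, so the Mayer--Vietoris sequence and induction on $|F|$ apply. Comparing $F=X$ with $F=X\setminus0$, we get a homology isomorphism
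$$\bigvee_AK_A\wedge\widehat{A^\circ}\longrightarrow\widehat{V^*}/\widehat{Z_{X\setminus0}}.$$

Alexander duality identifies the reduced homology of the target with $H^*(C;\Z)$ by the slant product along $(v,z)\mapsto v-z$. On the summand of $A$ this pairing is $(v,t,w)\mapsto v-t_A^{-1}q_A(t)-w$. Split $V^*=A^*\times A^\circ$. The first component is $t_A^{-1}\theta_A(v,t)$. The second is $-w$ plus a term independent of $w$, and this term can be scaled to zero. So the pairing is a suspension of $\theta_A$, which proves the proposition for integral cohomology.

Consequently the adjoint map of finite spectra $C_+\to\bigvee_AS^{2\dim A}\wedge DK_A$, where $D$ is the Spanier--Whitehead dual, is an equivalence. The general case follows.
\end{proof}

\begin{theorem}\label{product}
Let $\theta_A\theta_B:C_+\wedge K_A\wedge K_B\to S^{2\dim A+2\dim B}$ be the product formed with the diagonal of $C$. It is homotopic to $\theta_{A+B}\circ(1\wedge s_{A,B})$ if $A\cap B=0$, and it is null-homotopic otherwise. Consequently Theorem A holds.
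\end{theorem}

\begin{proof}
The product is represented by the map of pairs
\begin{equation}\label{pair}
(v,t,t')\mapsto\big((t_Av-q_A(t))|_A,\ (t'_Bv-q_B(t'))|_B\big)\in A^*\times B^*.
\end{equation}
Let $A\cap B=0$. Then $A^*\times B^*=(A+B)^*$, and the sum identifies $[0,A]\times[0,B]$ with a subposet $P$ of $[0,A+B]$. On $|P|=|[0,A]|\times|[0,B]|$, the coordinates of the vertices $0$ and $A+B$ are $\min(t_0,t'_0)$ and $\min(t_A,t'_B)$. Deform both coefficients of $v$ in (\ref{pair}) linearly to $\min(t_A,t'_B)$. A zero coefficient stays zero, and two positive coefficients stay positive, so no zeros appear over $\partial P$. The result is $\theta_q$ for the admissible map $q=(q_A|_A,q_B|_B)$. By Lemma \ref{unique} it is homotopic to the restriction of $\theta_{A+B}$.

Now let $0\ne d\in A\cap B$. Rescale the points $p_D$ so that ${\rm Re}\,p_D(d)\ge0$ for all $D\in X$ and ${\rm Re}\,p_0(d)>0$. (Choose $p_0$ with $p_0(d)\ne0$.) By Lemma \ref{unique} we may use the points $p_D$ for $\theta_A$ and the points $-p_D$ for $\theta_B$. At a zero of (\ref{pair}), the numbers $t_0,t_A,t'_0,t'_B$ are all positive. The first component then gives ${\rm Re}\,v(d)>0$, and the second gives ${\rm Re}\,v(d)<0$. So (\ref{pair}) has no zeros, and it represents the trivial class.
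\end{proof}

\section{Tree-like arrangements}

This section and the next two deal with hyperplane arrangements. We fix pairwise nonproportional nonzero linear forms $f_i$, $i\in E$, with kernels $H_i$, and we denote the complement by $M$. The ring $H^*(M;R)$ is the Orlik--Solomon algebra on the classes $e_i$ of the forms $df_i/(2\pi\sqrt{-1}f_i)$; see \cite{OT}.

\begin{lemma}\label{CMformal}
For a hyperplane arrangement, $CM(R)$ is quasi-isomorphic to $H^*(M;R)$.
\end{lemma}

\begin{proof}
The lattice is geometric, so the reduced homology of $K_A$ lies in the top dimension $\dim A$ \cite{Fo}. The cycles of top dimension form a subalgebra of $CM(R)$ that maps isomorphically onto its cohomology. By Theorem \ref{product} this cohomology is the ring $H^*(M;R)$.
\end{proof}

For a set $S$ of coordinates of a compact torus, $\TT^S$ denotes the subtorus on which all other coordinates equal $1$. For generic arrangements the following result is due to Hattori \cite{Ha}. Related results on line arrangements are in \cite{Fa,Wi}.

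\begin{proposition}\label{tori}
The complement of a tree-like arrangement is homotopy equivalent to a union of coordinate subtori.
\end{proposition}

\begin{proof}
Root the tree and number its vertices $1,\dots,n$ so that each $j<n$ has a parent $\pi(j)>j$. Put $L_S=\bigcap_{i\in S}H_i$, and let $M_j$ be the complement of $H_{j+1},\dots,H_n$. Define simplicial complexes and spaces by $\Delta_0=\{\emptyset\}$ and
$$\Delta_j=\Delta_{j-1}\cup\{S\cup j: S\in\Delta_{j-1},\ L_{S\cup j}\cap M_j\ne\emptyset\},$$
$$Q_j=\bigcup_{S\in\Delta_j}(L_S\cap M_j)\times\TT^S .$$
Note that $L_S\cap M_j\ne\emptyset$ for every $S\in\Delta_j$, and that $Q_0=M$. The space $Q_j$ is built by attaching the pieces $(L_S\cap M_j)\times\TT^S$, in order of increasing $|S|$, along $(L_S\cap M_j)\times\bigcup_{S'\subsetneq S}\TT^{S'}$. By the gluing lemma, homotopy equivalences of the first factors that are natural in $S$ induce a homotopy equivalence of such unions. In particular, the equivalences $f_n:L_S\cap M_{n-1}\to\CC^*$ give
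$$Q_{n-1}\simeq S^1\times\bigcup_{S\in\Delta_{n-1}}\TT^S.$$
It remains to prove that $Q_{j-1}\simeq Q_j$ for $0<j<n$.

Consider $y=f_j/f_{\pi(j)}:M_j\to\CC$. Call $c\in\CC$ exceptional if, for some $S\in\Delta_{j-1}$ and $B\subseteq\{j+1,\dots,n\}$, the form $f_j-cf_{\pi(j)}$ vanishes on $L_{S\cup B}$ and $f_{\pi(j)}$ does not. There are finitely many exceptional values. Fix $S\in\Delta_{j-1}$ and put $W=L_S\cap M_j$. The matroid of the forms $f_j-cf_{\pi(j)},f_{j+1},\dots,f_n$ on $L_S$ is the same for all other $c$. By Thom's isotopy lemma, as in \cite{Ra}, the map $y:W\to\CC$ is a locally trivial fibration over the nonexceptional values. Its fiber may be empty.

We claim that $0$ is not exceptional. Suppose $f_j$ vanishes on $L_{S\cup B}$. Then $S\cup B\cup j$ contains a circuit through $j$. This circuit meets $B$, because $L_S\not\subseteq H_j$. Its closure is a connected flat, hence a subtree, and it contains $j$ and a vertex that is not a descendant of $j$. So it contains $\pi(j)$, and $f_{\pi(j)}$ vanishes on $L_{S\cup B}$. This proves the claim.

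Choose a thin closed sector $\Omega$ with apex $0$ and a convex open neighborhood $\Omega'$ of it without exceptional values. Let $\vartheta:\CC^*\to S^1$ be a map of degree one that equals $1$ outside $\Omega$. Put
$$W'=(W\times1)\cup\big((W\cap y^{-1}\Omega)\times S^1\big)$$
and consider
$$L_S\cap M_{j-1}\longrightarrow W'\supset(W\times1)\cup\big((W\cap H_j)\times S^1\big),$$
where the arrow is $v\mapsto(v,\vartheta(y(v)))$. The inclusion is a homotopy equivalence, since $y$ is a trivial fibration over $\Omega$. The arrow is a homeomorphism over $\CC\setminus\Omega$. Over $\Omega'$ it is the product of the fiber with $\Omega'\setminus0\to(\Omega'\times1)\cup(\Omega\times S^1)$, a map of degree one between homotopy circles. So the arrow is an equivalence too. Both maps are natural in $S$. Multiplying by $\TT^S$ and taking the union over $S\in\Delta_{j-1}$ gives $Q_{j-1}\simeq Q_j$.
\end{proof}

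\section{Formality in positive characteristic}

In this section, we prove Theorem B. Fix a field $\kk$. For a matroid on a set $E$, let $\OS(E)$ be its Orlik--Solomon algebra, which is zero if there is a loop. For $b=\sum b_ie_i$ with coefficients in an extension $\kappa$ of $\kk$, let $H^q(E,b)$ be the cohomology of $\OS(E)\otimes\kappa$ with respect to multiplication by $b$. For $F\subseteq E$, let $\ft_F$ be the space of all $b$ supported on $F$ with $\sum b_i=0$. We call $b\in\ft_F$ {\it generic} if $|F|-1$ of its coordinates are algebraically independent over $\kk$.

We use the derivation $\partial$ with $\partial e_i=1$. We also use the exact sequence \cite[\S3.1]{OT}
\begin{equation}\label{delres}
0\to\OS^q(E\setminus i)\to\OS^q(E)\to\OS^{q-1}(E/i)\to0,
\end{equation}
whose second map sends $c'+e_ic$ to $c$ for $c,c'\in\OS(E\setminus i)$. If $b_i=0$, it is a sequence of complexes, up to sign. Part (i) of the next lemma is a weak form of the vanishing theorem of \cite{Y1}.

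\begin{lemma}\label{aomoto}
Let $E$ be loopless, let $F\subseteq E$ have rank $r$, and let $b\in\ft_F$ be generic.

(i) $H^q(E,b)=0$ for $q<r-1$.

(ii) The map $H^{r-1}(F,b)\to H^{r-1}(E,b)$ is injective. It is bijective if $F$ is a flat.

(iii) If $E$ is simple, $F$ is a flat and $a\in\kappa^E\setminus\ft_F$, then multiplication by $a$ is injective on $H^{r-1}(E,b)$.
\end{lemma}

\begin{proof}
For $i\notin F$ we have the exact sequence
$$H^{q-2}(E/i,b)\to H^q(E\setminus i,b)\to H^q(E,b)\to H^{q-1}(E/i,b).$$
The rank of $F$ in $E/i$ is at least $r-1$, and it is $r$ if $i$ lies outside the closure of $F$.

(i) Assume $r\ge2$ and use induction on $|E|$. If $E\ne F$, the sequence gives the result. If $E=F$ is independent, the complex is an exterior algebra with $b\ne0$, so it is acyclic. If $E=F$ is dependent, take $i$ in a circuit and specialize $b$ to a generic element of $\ft_{F\setminus i}$. This can only increase the cohomology. Since $F\setminus i$ has rank $r$, we are back in the first case.

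(ii) Add the elements of $E\setminus F$ one at a time, and apply (i) to the outer terms of the sequence.

(iii) By (ii), a nonzero class is represented by a cocycle $c\in\OS^{r-1}(F)\otimes\kappa$. Suppose $a_i\ne0$ for some $i\notin F$. The second map of (\ref{delres}) sends $ac$ to $a_ic$. The matroid $E/i$ is loopless and has the same restriction to $F$ as $E$ does. So the class of $a_ic$ is nonzero by (ii). If instead $a$ is supported on $F$, then $\partial a\ne0$. Since $\partial b=0$, the derivation $\partial$ acts on cohomology. By (i), $\partial[ac]=(\partial a)[c]-a[\partial c]=(\partial a)[c]\ne0$.
\end{proof}

Let $O$ be a complete Noetherian local $\kk$-algebra with maximal ideal $\mathfrak m$. A character $\chi:\pi_1(M)\to1+\mathfrak m$ is given by its values $\chi_i$ on the meridians. Let $T_F$ be the group of characters with $\chi_i=1$ for $i\notin F$ and $\prod\chi_i=1$.

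The comparison of twisted cohomology with the groups $H^*(E,b)$ is a familiar use of formality in characteristic zero; see \cite{DPS}. We need it for pairs of characters. The reason is that a quasi-isomorphism of associative algebras need not respect the group law on characters.

\begin{lemma}\label{theta}
Suppose $M$ is formal over $\kk$. There are power series $\Theta_i(\chi)=(\chi_i-1)+(\text{higher terms})$ over $\kk$ in the variables $\chi_j-1$ with the following property. For all $O$, $\chi$ and $\eta$, the complex $\OS(E)\otimes O$ with differential $\Theta(\chi\eta)-\Theta(\chi)$ computes the cohomology of $M$ in the rank one local system defined by $\eta$.
\end{lemma}

\begin{proof}
Replace $M$ by a finite simplicial set with one vertex, and let $D$ be its algebra of normalized cochains. Formality gives an $A_\infty$-quasi-isomorphism $(\phi_n):D\to\OS(E)$ that induces the identity on cohomology \cite{Ke}.

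The cochain $\tau_\chi=\chi-1\in D^1\otimes\mathfrak m$ satisfies $d\tau_\chi+\tau_\chi^2=0$. The differential
$$c\mapsto dc+\tau_{\chi\eta}\,c-(-1)^{\deg c}c\,\tau_\chi$$
weights the first face by $\chi\eta$ and the last face by $\chi$. So it computes cohomology with coefficients in $\eta$.

With the sign conventions of the bar construction, put
$$\Theta(\chi)=\sum_{n\ge1}\phi_n(\tau_\chi^{\otimes n}),\qquad
\Phi(c)=\sum_{i,j\ge0}\phi_{i+j+1}(\tau_{\chi\eta}^{\otimes i}\otimes c\otimes\tau_\chi^{\otimes j}).$$
The linear part of $\Theta$ is as stated. By the $A_\infty$-identities, $\Phi$ is a chain map to $\OS(E)\otimes O$ with differential
$$c\mapsto\Theta(\chi\eta)c-(-1)^{\deg c}c\,\Theta(\chi)=(\Theta(\chi\eta)-\Theta(\chi))c.$$
Modulo $\mathfrak m$ it equals $\phi_1$. Both complexes are finite and free over $O$, so $\Phi$ is a quasi-isomorphism.
\end{proof}

\begin{proposition}\label{cosets}
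If $M$ is formal over $\kk$ and $F$ is a connected flat, then
\begin{equation}\label{good}
\Theta(\chi\eta)-\Theta(\chi)\in\ft_F\quad\text{for all $\chi$ and all $\eta\in T_F$.}
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $F$ has rank $r\ge2$. We must prove an identity of power series in the variables $\chi_i-1$ and in $|F|-1$ of the variables $\eta_i-1$, $i\in F$. Substitute $\eps x_i$ and $\eps s_i$ for them, and take $\kappa=\kk(x,s)$ and $O=\kappa[[\eps]]$. Then
$$b=\eps^{-1}(\Theta(\chi\eta)-\Theta(\chi))=b^{(0)}+\eps b^{(1)}+\cdots,$$
where $b^{(0)}$ is a generic element of $\ft_F$. We have to show that every $b^{(N)}$ lies in $\ft_F$.

Let $M_F$ be the complement of the hyperplanes in $F$. Its projectivization has the homotopy type of a complex of dimension $r-1$. The Euler characteristic of this complex is, up to sign, Crapo's invariant of $F$, which is nonzero for a connected matroid \cite{Cr}. The character $\eta$ comes from the projectivization, which is a retract of $M_F$. In turn, $M\to M_F$ has a homotopy section, given by a small ball around a general point of $L_F$. Hence $M$ has nonzero cohomology with coefficients in $\eta$, over $\kappa((\eps))$, in some degree $q\le r-1$.

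By Lemma \ref{theta} and the universal coefficient theorem, there is $c\in\OS^q(E)\otimes O$ with $bc=0$ whose reduction $\bar c$ is nonzero in $H^q(E,b^{(0)})$. By Lemma \ref{aomoto}(i), $q=r-1$.

Suppose $b^{(N)}$ is the first coefficient outside $\ft_F$, and put $b'=\sum_{j<N}\eps^jb^{(j)}$. Then
$$b'c=-\eps^N\big(b^{(N)}\bar c+\eps(\cdots)\big).$$
Since $b'$ lies in $\ft_F$ and $b^{(0)}$ is generic, the rank of multiplication by $b'$ does not drop modulo $\eps$. So the image of this multiplication is a direct summand, and it contains $b^{(N)}\bar c+\eps(\cdots)$. Reducing modulo $\eps$, we find that $b^{(N)}\bar c$ is a coboundary for $b^{(0)}$. This contradicts Lemma \ref{aomoto}(iii).
\end{proof}

We need the following theorem of Duchet, Flament and Slater \cite[Chapter 5]{Be}. A family of nonempty subsets of a finite set $E$ consists of subtrees of some tree on $E$ if and only if two conditions hold: every pairwise intersecting subfamily has a common element, and the intersection graph has no induced cycle of length at least $4$.

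\begin{theorem}\label{criterion}
The four conditions of Theorem B are equivalent.
\end{theorem}

\begin{proof}
Lemma \ref{CMformal} gives (i)$\Leftrightarrow$(ii), and Proposition \ref{tori} gives (iii)$\Rightarrow$(iv).

The implication (iv)$\Rightarrow$(ii) is known. The normalized chains of the simplicial circle have zero differential. The shuffle map from their tensor power to the chains of the torus is a map of coalgebras \cite{EM} that respects coordinate subtori. Restrict it to a union of such subtori and dualize.

Assume (ii). Some prime $p$ is not invertible in $R$, so $R$ maps to a field $\kk$ of characteristic $p$. By derived extension of scalars, $M$ is formal over $\kk$. Property (\ref{good}) holds for connected flats, hence for their intersections.

Suppose the arrangement is not tree-like. We claim that there are sets $F_i$, $i\in\Z/m$, $m\ge3$, satisfying (\ref{good}), such that each $B_i=F_i\cap F_{i+1}$ is nonempty and no element lies in three of the sets or in two nonconsecutive ones. An induced cycle of length at least $4$ in the intersection graph provides such sets. If there is none, take a minimal pairwise intersecting family $G_1,\dots,G_l$ of connected flats without a common element. Then $G_1$, $G_2$ and $G_3\cap\dots\cap G_l$ will do.

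Choose one element in each $B_i$. Consider the characters with value $t_i$ at the $i$-th chosen element and $1$ elsewhere, where $t_1\cdots t_m=1$. The $i$-th {\it move} with parameter $s$ replaces $(t_{i-1},t_i)$ by $(t_{i-1}s^{-1},t_is)$. It is multiplication by an element of $T_{F_i}$, so it changes $\Theta$ by an element of $\ft_{F_i}$.

The sum $\sum_{j\in B_i}\Theta_j$ is therefore unchanged by all moves except the $i$-th and the $(i+1)$-st. The remaining moves connect any two of our characters with the same $t_i$. Hence this sum is a power series
$$D_i(t_i)=(t_i-1)+\cdots.$$
Now perform all $m$ moves with the same $s$, beginning with the $i$-th. We return to the initial character, so the increments of $\Theta$ add up to zero. The first increment is thus supported on $F_i\cap\bigcup_{j\ne i}F_j=B_{i-1}\sqcup B_i$, and the sum of its coordinates is zero. Starting from a character with $t_{i-1}=s$ and $t_i=t$, which exists since $m\ge3$, we get
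$$D_i(ts)=D_i(t)+D_{i-1}(s).$$
Setting $t=1$ gives $D_{i-1}=D_i$. So $D_i(t^p)=pD_i(t)=0$. But $D_i(t^p)=(t-1)^p+\cdots\ne0$, a contradiction.
\end{proof}

\begin{corollary}
The ordered configuration space of $n\ge4$ points in $\CC$ is formal over $R$ if and only if $R$ is a $\Q$-algebra.
\end{corollary}

\begin{proof}
The connected flats $\{12,13,23\}$, $\{12,14,24\}$ and $\{13,14,34\}$ meet pairwise and have no common element. Rational formality is classical \cite{Br}.
\end{proof}

\section{Triple products and flat line bundles}

In this section, we construct hyperplane arrangements with one lattice and different triple products. The idea of separating arrangements by an invariant of third order is Rybnikov's \cite{Ry}.

We use the tensor form of the Massey product. Let $\kk$ be $\Z$ or a field. Let $D$ be a DGA over $\kk$ whose groups $H_s=H^{n_s}(D)$, $s=1,2,3$, are free of finite rank. Let $\K_{12}\subseteq H_1\otimes H_2$ and $\K_{23}\subseteq H_2\otimes H_3$ be the kernels of multiplication, and put $\K=(\K_{12}\otimes H_3)\cap(H_1\otimes\K_{23})$. Choose linear maps $\alpha_s$ that assign representing cocycles to classes, and linear maps $h:\K_{12}\to D$, $h':\K_{23}\to D$ with $dh=\alpha_1\alpha_2$ and $dh'=\alpha_2\alpha_3$. We get
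$$\mu=[h\alpha_3-(-1)^{n_1}\alpha_1h']:\K\to H^{n_1+n_2+n_3-1}(D).$$
A change of the $\alpha_s$ can be absorbed in $h$ and $h'$. So the possible maps $\mu$ form a coset of the group of maps $\varphi\cdot1+1\cdot\psi$, where $\varphi:\K_{12}\to H^{n_1+n_2-1}(D)$ and $\psi:\K_{23}\to H^{n_2+n_3-1}(D)$. This coset is natural in $D$, and it contains $0$ if $D$ is formal.

Let $\Gamma$ be a finite connected simplicial complex of dimension $2$ with ordered vertices, in which every cycle of three edges bounds a triangle. Barycentric subdivisions have this property. Let $g$ be a $1$-cocycle of $\Gamma$ with values in $\CC^*$, so that $g_{ij}g_{jk}=g_{ik}$ for each triangle $i<j<k$. Denote by $c_1(g)\in H^2(\Gamma;\Z)$ its image under the Bockstein map of the exponential sequence.

Let $E$ be the set of vertices and edges of $\Gamma$. Take a variable $w_i$ for each vertex and consider the forms
$$f_i=w_i,\qquad f_{ij}=w_i-g_{ij}w_j\quad(i<j).$$
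The dependent triples are exactly the sets $\{i,j,ij\}$ for edges and $\{ij,jk,ik\}$ for triangles. Restrict the forms to a subspace $W$ of dimension $3$ on which all other triples stay independent, and let $M_g\subset W$ be the complement. The matroid does not depend on $g$, so we identify all the rings $H^*(M_g)$. We study $\mu$ for $n_1=n_2=n_3=1$.

For an edge $ij$ put $\xi_{ij}=e_j-e_i$ and $\omega_{ij}=e_{ij}-e_i$. For a triangle $\sigma=(i<j<k)$ put
$$x=\xi_{ij},\quad y=\xi_{jk},\quad a=\omega_{ij}-\omega_{ik},\quad b=\omega_{jk}-\omega_{ik}.$$
Then $a=e_{ij}-e_{ik}$ and $b+x=e_{jk}-e_{ik}$. The relations that define $H^2$ as a quotient of $\Lambda^2H^1$ are
\begin{equation}\label{relations}
\xi_{ij}\omega_{ij}=0,\qquad a(b+x)=0.
\end{equation}
Since $\xi_{ik}=x+y$, we have
\begin{equation}\label{boundary}
x\otimes a+y\otimes b=\xi_{ij}\otimes\omega_{ij}+\xi_{jk}\otimes\omega_{jk}-\xi_{ik}\otimes\omega_{ik}.
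\end{equation}
The two expressions
\begin{align*}
\zeta_\sigma&=(x\otimes a+y\otimes b)\otimes b+(x\otimes a+a\otimes x)\otimes x\\
&=y\otimes(b\otimes b)+x\otimes(a\otimes(b+x))+a\otimes(x\otimes x)
\end{align*}
show that the tensor $\zeta_\sigma$ lies in $\K$.

Let $\ell:H^1\to\kk$ be the sum of the coefficients of all edges, and let $\ell_\sigma$ be the coefficient of $e_{jk}$. Both vanish on every $\xi_e$, and $\ell$ vanishes on $a$ and $b$ for every triangle. By (\ref{relations}), the formula
$$\gamma_\sigma(uv)=\ell(u)\ell_\sigma(v)-\ell(v)\ell_\sigma(u)$$
defines a linear function on $H^2$.

\begin{proposition}\label{chern}
For every choice of $\mu$ on $M_g$, the cochain $\sigma\mapsto\gamma_\sigma\mu(\zeta_\sigma)$ represents the image of $-c_1(g)$ in $H^2(\Gamma;\kk)$.
\end{proposition}

\begin{proof}
For $u\in H^1$ we have $\gamma_\sigma(ub)=\ell(u)$ and $\gamma_\sigma(ux)=\gamma_\sigma(uy)=\gamma_\sigma(ua)=0$. By (\ref{boundary}), for any $\varphi$ and $\psi$,
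\begin{equation}\label{cobound}
\gamma_\sigma(\varphi\cdot1+1\cdot\psi)(\zeta_\sigma)=(\delta c_\varphi)(\sigma),
\qquad c_\varphi(e)=\ell\varphi(\xi_e\otimes\omega_e).
\end{equation}
So the class does not depend on $\mu$. The product $H^1\otimes H^1\to H^2$ is a surjection of free abelian groups, so integral choices of $h,h'$ reduce to choices over $\kk$. It therefore suffices to treat one choice over $\Z$.

Use the singular simplexes with all vertices at a base point, and take $h=h'$. Identify $H^*(M_g)$ with the algebra generated by the logarithmic forms \cite{Br}. By \cite{Ch}, the iterated integrals $J(z)$, for $z$ in $\K_{12}$ or in $\K$, are functions on $\pi_1(M_g)$. So they are complex $1$-cochains. The formula for an iterated integral over a product of loops says that
$$\delta J=-\alpha\alpha\ \text{ on }\K_{12},\qquad\delta J=-(J\alpha+\alpha J)\ \text{ on }\K.$$
Thus $\varphi=h+J$ maps $\K_{12}$ to $H^1(M_g;\CC)$, and $\mu=\varphi\cdot1+1\cdot\varphi$ over $\CC$. By (\ref{cobound}), our integral cochain is the coboundary of the complex cochain $c_\varphi$.

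Let $\lambda$ be a loop with homology class $\ell$. Since $h$ is integral, $c_\varphi(e)$ is congruent to $J(\xi_e\otimes\omega_e)(\lambda)$ modulo $\Z$. For $e=ij$, the forms $\xi_e$ and $\omega_e$ are the logarithmic forms of $\rho_e=g_{ij}w_j/w_i$ and $1-\rho_e$. Since $\ell(\xi_e)=0$, along $\lambda$ we can write $\rho_e=\exp(2\pi\sqrt{-1}\,L)$, where $L$ is a closed path in $\CC\setminus\Z$. Then
$$J(\xi_e\otimes\omega_e)(\lambda)=\frac1{2\pi\sqrt{-1}}\oint(L-L(0))\,d\log\big(1-e^{2\pi\sqrt{-1}L}\big)\equiv-L(0)\pmod\Z.$$
Indeed, the residue of $L\,d\log(1-e^{2\pi\sqrt{-1}L})$ at an integer $n$ is $n$, and $\ell(\omega_e)=1$.

So $\exp(-2\pi\sqrt{-1}\,c_\varphi(ij))$ is the value of $g_{ij}w_j/w_i$ at the base point. This cocycle is cohomologous to $g$. Therefore $\delta c_\varphi$ represents $-c_1(g)$.
\end{proof}

\begin{remark}\label{real}\rm
Let $\kk$ be a field of odd characteristic. Take $g=1$ and $W$ real. Complex conjugation acts on $H^q(M_1)$ by $(-1)^q$. So the coset of $\mu$ equals its negative, and it contains $0$. By Proposition \ref{chern} this fails for $M_g$ when $c_1(g)\ne0$ over $\kk$. Thus, for line arrangements, the vanishing of the triple product in tensor form is not combinatorial. A question of this kind about Massey products is raised in \cite{LMW}.
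\end{remark}

\section{Highly connected complements}

In this section, we multiply the classes of $M=M_g$ by classes of large spheres and remove all cohomology of low degree. Three spheres carry the triple product. Further spheres mark the individual hyperplanes.

Let $S=\{1,2,3\}\sqcup E$. Put $E_s=E$ for $s=1,2,3$ and $E_s=\{s\}$ for $s\in E$. For $I\subseteq S$, let $M_I\subseteq W$ be the complement of the hyperplanes in $\bigcup_{s\in I}E_s$. Fix an integer $q\ge|S|+5$. Choose numbers $d'_s<d_s$, $s\in S$, that are all distinct and belong to the sequence $q,2q,4q,\dots$. For $z_s\in\CC^{d_s}$, let $z'_s$ consist of its first $d'_s$ coordinates.

Let $N_g\subset W\times\prod_s\CC^{d_s}$ be the complement of the subspaces
$$\{z_s=0\},\qquad\{f_i=0,\ z'_s=0\}\qquad(s\in S,\ i\in E_s).$$
The codimensions of their intersections depend only on the matroid on $E$. So the labeled lattice does not depend on $g$. All the subspaces have codimension at least $q$, so $N_g$ is $(2q-2)$-connected.

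The space $N_g$ contains $M\times P$, where $P=\prod_s(\CC^{d_s}\setminus0)$. Let $u_s\in H^{2d_s-1}(P)$ be the standard generators. Put $u_I=\prod_{s\in I}u_s$ and $n_I=\deg u_I$.

\begin{lemma}\label{restrict}
For $I\subseteq S$ and $j=0,1,2$, the restriction
$$H^{n_I+j}(N_g)\to H^{n_I+j}(M\times P)=H^j(M)u_I$$
is injective, and its image is $H^j(M_I)u_I$.
\end{lemma}

\begin{proof}
For each $s$, consider three conditions on a point $(w,z)$:
$$\text{(a) } w\in M_{\{s\}},\ z_s\ne0;\qquad\text{(b) } w\in M_{\{s\}},\ z'_s\ne0;\qquad\text{(c) } z'_s\ne0.$$
The space $N_g$ is defined by requiring ``(a) or (c)'' for each $s$, and (b) means ``(a) and (c)''.

Imposing one of these four conditions for each $s$ always gives an arrangement complement. Flags in its lattice have length at most $2|S|+3$. By Proposition \ref{split}, its cohomology lies in degrees between $\Sigma-2|S|-3$ and $\Sigma+6$, where $\Sigma=\sum\delta_s$ and $\delta_s\in\{0,2d'_s,2d_s\}$. Different choices of the $\delta_s$ give sums at least $2q$ apart. So the only choice that contributes to the degrees $n_I+j$, $|j|\le3$, is $\delta_s=2d_s$ for $s\in I$ and $\delta_s=0$ for $s\notin I$.

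Fix the conditions at all indices but $s$, and consider these degrees. If $s\in I$, the spaces (b) and (c) have no cohomology, since $\delta_s=2d_s$ does not occur for them. If $s\notin I$, the spaces (a) and (b) are, up to homotopy, products of one and the same space with spheres whose top classes do not contribute. So the restriction from (a) to (b) is an isomorphism.

By the Mayer--Vietoris sequence we may replace ``(a) or (c)'' by (a) for $s\in I$ and by (c) for $s\notin I$, one index at a time, without changing $H^{n_I+j}$ for $j=0,1,2$. We arrive at
$$M_I\times\prod_{s\in I}\{z_s\ne0\}\times\prod_{s\notin I}\{z'_s\ne0\},$$
whose cohomology in degree $n_I+j$ is $H^j(M_I)u_I$. Now restrict both this space and $M\times P$ to their intersection. The map of the lemma becomes $H^j(M_I)\to H^j(M)$, which is injective by (\ref{delres}).
\end{proof}

Consider the triple product in the degrees $2d_1,2d_2,2d_3$. By the lemma, restriction to $M\times P$ is an isomorphism on every group that enters its definition. The algebra $S^*(M)\otimes\bigotimes_sS^*(\CC^{d_s}\setminus0)$ is a model of $M\times P$. In it we can multiply the choices $\alpha_s,h,h'$ made for $M$ by cocycles representing $u_s$, $u_1u_2$ and $u_2u_3$, with suitable signs. Hence, as cosets,
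\begin{equation}\label{transfer}
\mu(N_g)=\pm\mu(M_g)\,u_1u_2u_3,
\end{equation}
with a sign independent of $g$.

\begin{theorem}\label{main}
Let $\kk$ be $\Z$ or a field. If $N_g$ and $N_{g'}$ have a common model over $\kk$, then $c_1(g)=\lambda c_1(g')$ in $H^2(\Gamma;\kk)$ for some unit $\lambda\in\kk$.
\end{theorem}

\begin{proof}
A common model gives a ring isomorphism $\Psi:H^*(N_g)\to H^*(N_{g'})$ that preserves triple products. We name classes by their restrictions, using Lemma \ref{restrict}.

For $s=1,2,3$ we have $\Psi(u_s)=\epsilon_su_s$ and $\Psi(vu_s)=\epsilon_s\Psi_s(v)u_s$, where $\epsilon_s$ is a unit and $\Psi_s$ is an automorphism of $H^1(M)$. The relations $(vu_s)u_t=-(vu_t)u_s$ give $\Psi_1=\Psi_2=\Psi_3$.

For $i\in E$, the class $e_iu_i$ spans $H^{2d_i}$, so $\Psi$ multiplies it by a unit. The relation $(e_iu_i)(e_iu_1)=0$ then gives $e_i\Psi_1(e_i)=0$. Applying $\partial$, we get $\Psi_1(e_i)=\lambda_ie_i$ with a unit $\lambda_i$.

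If $vv'=0$ in $H^2(M)$, then $(vu_1)(v'u_2)=0$, and so $\Psi_1(v)\Psi_1(v')=0$. For a dependent triple $\{i,j,k\}\subseteq E$ this gives
$$(\lambda_ie_i-\lambda_ke_k)(\lambda_je_j-\lambda_ke_k)=0.$$
Applying $\partial$ again, we find $\lambda_i=\lambda_j=\lambda_k$. Since $\Gamma$ is connected, all $\lambda_i$ equal one unit $\lambda$.

Put $\epsilon=\epsilon_1\epsilon_2\epsilon_3$. Then $\Psi$ acts on the source of the triple product by $\lambda^3\epsilon$. The target is spanned by the products $(vu_1)(v'u_2)u_3$, so $\Psi$ acts on it by $\lambda^2\epsilon$. By (\ref{transfer}), the cosets $\mu(M_g)$ and $\lambda\mu(M_{g'})$ coincide. Proposition \ref{chern} completes the proof.
\end{proof}

\begin{corollary}\label{nomodel}
Let $p$ be a prime and $r\ge1$. There are $r$-connected complements $N^0,\dots,N^{p-1}$ with one labeled lattice that have the following properties.

(i) $N^0$ and $N^1$ have no common model over any commutative ring in which $p$ is not invertible.

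(ii) $N^a$ and $N^b$ are not homotopy equivalent unless $a\equiv\pm b\pmod p$.

(iii) The arrangements of $N^1,\dots,N^{p-1}$ are Galois conjugate.
\end{corollary}

\begin{proof}
Let $\Gamma$ triangulate a circle with a disk attached by a map of degree $p$. Then $H^2(\Gamma;\Z)=\Z/p$ is generated by $c_1(g)$ for a cocycle $g$ with values in the $p$-th roots of unity. Take $W$ defined over $\Q$ and generic for all powers of $g$. Take $q>r$ and put $N^a=N_{g^a}$. Then (iii) is clear, and (ii) is Theorem \ref{main} over $\Z$. For (i), extend scalars to a residue field of characteristic $p$ and apply Theorem \ref{main} again.
\end{proof}

Finally, we show that Theorem B has no analogue for general subspaces.

\begin{proposition}\label{nocriterion}
Let $\kk$ be a field of odd characteristic $p$. There are two arrangements with the same labeled lattice such that $CM(\kk)$ is a model of one complement and not of the other.
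\end{proposition}

\begin{proof}
Take $\Gamma$, $g$ and $W$ as in the last proof, but carry out the construction with $S=\{1,2,3\}$ only. Lemma \ref{restrict} and (\ref{transfer}) remain valid, so $N_g$ is not formal over $\kk$. By Theorem \ref{product}, it suffices to prove that $N_1$ and $CM(\kk)$ are both formal. We use minimal $A_\infty$-models \cite{Ke}.

Put $P'=\prod_s\{z'_s\ne0\}$. Then $N_1$ is the homotopy pushout of $P'\leftarrow M_1\times P'\to M_1\times P$. The inclusion $P'\subset P$ is null-homotopic, so the second map factors through $M_1$ up to homotopy. Also, $M_1$ is contractible in the join $M_1*P'$. This gives a splitting of the kind used in \cite{GT}:
$$N_1\simeq(M_1*P')\vee\big((M_1\times P)/(M_1\times{\rm pt})\big).$$
The join is a suspension, so it is formal. The reduced cochains of the second summand have the minimal model $H^*(M_1)\otimes\tilde H^*(P)$. Its operation $m_n$ is that of $M_1$ tensored with the $n$-fold product in $\tilde H^*(P)$, so $m_n=0$ for $n\ge4$. As in Remark \ref{real}, complex conjugation shows that the Hochschild class of $m_3$ for $M_1$ equals its negative. Hence we may take $m_3=0$, and $N_1$ is formal.

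An element of the lattice has the form
$$A=A_0\oplus\bigoplus_{s\in I}(\CC^{d_s})^*\oplus\bigoplus_{s\in J}(\CC^{d'_s})^*,$$
where $I\cap J=\emptyset$ and $A_0$ is spanned by some of the $f_i$. The reduced homology of $K_A$ is computed by the complex spanned by the sets of atoms with sum $A$, graded by cardinality. For $J'\subseteq S$, let $D(J')$ be the analogous complex of the subsets of $E\times J'$ whose forms span $A_0$. Our complex is the quotient of $D(I\cup J)$ by the subcomplexes $D((I\cup J)\setminus s)$, $s\in J$, shifted by $|I|$.

Repeating atoms does not change homology. So the inclusions among the $D(J')$ with $J'\ne\emptyset$ are quasi-isomorphisms, and by \cite{Fo} their homology lies in degree $\dim A_0$. Also $D(\emptyset)=0$ if $A_0\ne0$. It follows that $K_A$ is acyclic if both $I$ and $J$ are nonempty. Its homology lies in degree $\dim A_0+|I|$ if $J=\emptyset$, and in degree $\dim A_0+|J|-1$ if $I=\emptyset\ne J$.

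Choose the minimal model of $CM(\kk)$ compatibly with the grading by $X$. Then $m_n$ vanishes on classes labeled by $A_1,\dots,A_n$ unless the sum of these spaces is direct. In that case it takes values in the summand of this sum and raises the total homological degree by $n-2$. Consider nonzero $A_1,\dots,A_n$. If all have $J=\emptyset$, the degrees found above are additive, so $n=2$. If all have $I=\emptyset$, the degree would have to rise by $n-1$, which is impossible. In the remaining case the target is zero. Thus $m_n=0$ for $n\ge3$, and $CM(\kk)$ is formal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} C. Berge, ``Hypergraphs'', North-Holland, Amsterdam, 1989.

\bibitem{Br} E. Brieskorn, Sur les groupes de tresses, S\'eminaire Bourbaki 1971/72, Lecture Notes in Math. {\bf 317}, Springer, 1973, 21--44.

\bibitem{Ch} K.-T. Chen, Iterated path integrals, Bull. Amer. Math. Soc. {\bf 83} (1977), 831--879.

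\bibitem{CH1} J. Cirici and G. Horel, \'Etale cohomology, purity and formality with torsion coefficients, corrected version, arXiv:1806.03006.

\bibitem{CH2} J. Cirici and G. Horel, On the $\ell$-adic homotopy type of configuration spaces, arXiv:2606.31949.

\bibitem{Cr} H. Crapo, A higher invariant for matroids, J. Combin. Theory {\bf 2} (1967), 406--417.

\bibitem{DCP} C. De Concini and C. Procesi, Wonderful models of subspace arrangements, Selecta Math. {\bf 1} (1995), 459--494.

\bibitem{DGM} P. Deligne, M. Goresky and R. MacPherson, L'alg\`ebre de cohomologie du compl\'ement, dans un espace affine, d'une famille finie de sous-espaces affines, Michigan Math. J. {\bf 48} (2000), 121--136.

\bibitem{DPS} A. Dimca, S. Papadima and A. Suciu, Topology and geometry of cohomology jump loci, Duke Math. J. {\bf 148} (2009), 405--457.

\bibitem{EM} S. Eilenberg and J. C. Moore, Homology and fibrations I, Comment. Math. Helv. {\bf 40} (1966), 199--236.

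\bibitem{Fa} K.-M. Fan, Direct product of free groups as the fundamental group of the complement of a union of lines, Michigan Math. J. {\bf 44} (1997), 283--291.

\bibitem{Fo} J. Folkman, The homology groups of a lattice, J. Math. Mech. {\bf 15} (1966), 631--636.

\bibitem{GM} M. Goresky and R. MacPherson, ``Stratified Morse Theory'', Springer, 1988.

\bibitem{GT} J. Grbi\'c and S. Theriault, The homotopy type of the complement of a coordinate subspace arrangement, Topology {\bf 46} (2007), 357--396.

\bibitem{Ha} A. Hattori, Topology of $\CC^n$ minus a finite number of affine hyperplanes in general position, J. Fac. Sci. Univ. Tokyo {\bf 22} (1975), 205--219.

\bibitem{Ke} B. Keller, Introduction to $A$-infinity algebras and modules, Homology Homotopy Appl. {\bf 3} (2001), 1--35.

\bibitem{LMW} Y. Liu, L. Maxim and B. Wang, Spectral sequences, Massey products and homology of covering spaces, arXiv:2511.11893.

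\bibitem{LS} M. de Longueville and C. Schultz, The cohomology rings of complements of subspace arrangements, Math. Ann. {\bf 319} (2001), 625--646.

\bibitem{Ma} D. Matei, Massey products of complex hypersurface complements, arXiv:math/0505391.

\bibitem{OT} P. Orlik and H. Terao, ``Arrangements of Hyperplanes'', Springer, 1992.

\bibitem{Ra} R. Randell, Lattice-isotopic arrangements are topologically isomorphic, Proc. Amer. Math. Soc. {\bf 107} (1989), 555--559.

\bibitem{Ry} G. Rybnikov, On the fundamental group of the complement of a complex hyperplane arrangement, Funct. Anal. Appl. {\bf 45} (2011), 137--148.

\bibitem{Sa} P. Salvatore, Non-formality of planar configuration spaces in characteristic two, arXiv:1701.06816.

\bibitem{Su} A. Suciu, Profinite completions and cohomology jump loci, arXiv:2609.38675.

\bibitem{Wi} K. Williams, Line arrangements and direct products of free groups, Algebr. Geom. Topol. {\bf 11} (2011), 587--604.

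\bibitem{Y1} S. Yuzvinsky, Cohomology of the Brieskorn--Orlik--Solomon algebras, Comm. Algebra {\bf 23} (1995), 5339--5354.

\bibitem{Y2} S. Yuzvinsky, Small rational model of subspace complement, Trans. Amer. Math. Soc. {\bf 354} (2002), 1921--1945; arXiv:math/9806143.

\bibitem{Za} A. Zakharov, Rational homotopy type of complements of submanifold arrangements, arXiv:2211.05033.

\bibitem{ZZ} G. Ziegler and R. \v Zivaljevi\'c, Homotopy types of subspace arrangements via diagrams of spaces, Math. Ann. {\bf 295} (1993), 527--548.

\end{thebibliography}
\end{document}
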